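\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Critical dynamics of condensing zero-range processes]{Critical dynamics of condensing zero-range processes: a stable scaling limit and the relaxation time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the symmetric zero-range process with rates $g(k)\approx1+\alpha/k$, $1<\alpha<3$, on a ring of $L$ sites at the threshold of condensation. We prove that its fluctuations, which have size $L^{1/(\alpha-1)}$, converge on the time scale
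$$\theta_L=L^{(\alpha+1)/(\alpha-1)}$$
to an infinite-dimensional non-Gaussian diffusion, the Langevin dynamics of a bridge of the spectrally positive $(\alpha-1)$-stable process. On the same scale, the level-two large deviation rate functions $\Gamma$-converge, along measures with uniformly integrable densities, to the Fisher information of this bridge.

We also determine the order of the relaxation time uniformly across the transition. With $N$ particles it is $L^2\xi^{3-\alpha}+\xi^{\alpha+1}$, where $\xi=\xi(L,N)$ is an explicit cluster scale. In particular, the dynamical critical exponent is $(\alpha+1)/(\alpha-1)>2$.
\end{abstract}

\maketitle

\section{Introduction}

Condensation is a phase transition in which a single site collects a positive fraction of the particles. Its standard model is the zero-range process with rates $g(k)\approx 1+\alpha/k$ \cite{Evans}. The stationary measures are well understood, both above the critical density \cite{GSS,AL} and near it \cite{AGL13}.

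The dynamics is best understood on a fixed graph with $N\to\infty$ particles. On the time scale $N^2$, clusters exchange mass according to an absorbed diffusion \cite{BJL,BCL}. On the time scale $N^{1+\alpha}$, the surviving cluster moves as a Markov chain \cite{BL,Seo}. Choi \cite{Choi} showed that these two motions are the two terms in the $\Gamma$-expansion of the level-two large deviation rate function.

The phase transition itself appears only when the number $L$ of sites diverges. At a fixed supercritical density, Armend\'ariz, Grosskinsky and Loulakis \cite{AGL17} proved for $\alpha>20$ that the condensate moves as a L\'evy process on the scale $L^{1+\alpha}$. The dynamics at the transition has been studied by scaling arguments and simulation \cite{God,PJ}. To our knowledge, in the range $\alpha<3$ where the critical variance is infinite, neither its time scale nor its limit had been established. This paper finds both.

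At the transition there are clusters of all sizes up to $\sigma_L=L^{1/(\alpha-1)}$. Two of the largest are separated by a resistance of order $L$, so they exchange their mass in time $L\sigma_L^2$. This is also the time $\sigma_L^{1+\alpha}$ in which such a cluster changes its position. The two scales of \cite{Choi} therefore merge, and the limit must describe infinitely many clusters which are born, exchange mass and disappear.

Classical equilibrium fluctuation theory gives Gaussian limits \cite[Chapter 11]{KL}. Non-Gaussian critical fluctuations were recently obtained for a reaction--diffusion model (see \cite{CLT} and the references there), where the critical observable is one-dimensional. Our dynamics is conservative and has nearest-neighbour jumps, and its whole fluctuation field is non-Gaussian.

\subsection*{$\Gamma$-convergence and scaling limits}
In \cite{Choi}, $\Gamma$-convergence is deduced from a limit process that is already known. Here we go in the opposite direction. We prove Mosco convergence of the Dirichlet forms and obtain the process from it. This method has been used for interface measures that are log-concave, or are perturbations of such measures \cite{ASZ,BZ,GW}. A stable bridge is of neither kind. The main difficulty is to show that every limit of functions with bounded energy lies in the closure of the smooth cylinder functions.

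We reduce this to a comparison of the canonical measures with $n-1$ and $n$ particles, uniform over the phase diagram. Comparisons of this type underlie the spectral gap estimate of \cite{LSV}. That estimate, like the one for constant rates \cite{Morris}, concerns models without condensation. We derive our comparison from a new Poincar\'e inequality, which also gives the relaxation time.

Its proof treats one site as a reservoir, so that the conservation law becomes an inequality constraint. This constraint has a favourable sign in the discrete Bochner identity of \cite{BCDP}. Applying one-dimensional inequalities along coordinate lines within Bochner's formula is an idea of Klartag \cite{Klartag}. We then remove the resulting weights by a Lyapunov argument in the spirit of \cite{BBCG}.

\section{Main Results for Zero-Range Processes}

\subsection{Condensing zero-range process}
Fix $1<\alpha<3$ and rates $g:\bb N=\{0,1,\dots\}\to[0,\infty)$ such that
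\begin{equation}\label{g}
g(0)=0,\qquad g(1)\ge1,\qquad g(k)>1\ \ (k\ge2),\qquad g(k)=1+\frac\alpha k+O(k^{-2}).
\end{equation}
This covers $g(k)=1+\alpha/k$ and the rates of \cite{BL,Choi}. Put $a(k)=g(1)\cdots g(k)$, $a(0)=1$ and $a(\eta)=\prod_xa(\eta_x)$. Write $\e_x$ for a single particle at $x$.

The zero-range process $\eta(t)$ with $N$ particles on $\bb Z_L=\bb Z/L\bb Z$, $L\ge3$, has generator
$$(\mc LF)(\eta)=\sum_{x\in\bb Z_L}\sum_{y=x\pm1}g(\eta_x)\big(F(\eta-\e_x+\e_y)-F(\eta)\big).$$
It is reversible for the probability measure $\mu_{L,N}(\eta)\propto1/a(\eta)$. Let $\mc D(F)=-\mu_{L,N}(F\mc LF)$, and let $t_{\rm rel}=\sup_F\Var(F)/\mc D(F)$ be the inverse spectral gap.

For $0<\xi\le\infty$, let $\nu_\xi(k)\propto e^{-k/\xi}/a(k)$ be a probability measure on $\bb N$, with mean $\rho(\xi)$. The critical measure satisfies $\nu_\infty(k)\sim c_gk^{-\alpha}$. The critical density $\rho_c=\rho(\infty)$ is finite exactly when $\alpha>2$.

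\subsection{Relaxation time}
Define the \emph{cluster scale} $\xi=\xi(L,N)$ as the unique solution of
\begin{equation}\label{xi}
N=L\rho(\xi)+\xi .
\end{equation}

\begin{theorem}\label{gap}
For each $\delta>0$ there is $C=C(g,\delta)$ such that, for all $L\ge3$ and $N\ge\delta L$,
$$C^{-1}\big(L^2\xi^{3-\alpha}+\xi^{\alpha+1}\big)\le t_{\rm rel}\le C\big(L^2\xi^{3-\alpha}+\xi^{\alpha+1}\big).$$
\end{theorem}

For fixed $L$ this is the metastable scale $N^{1+\alpha}$. For fixed densities below and above $\rho_c$ it is $L^2$ and $L^{1+\alpha}$, respectively. The two terms balance when $\xi$ is of order $L^{1/(\alpha-1)}$, which is the regime we study next.

\subsection{Limiting diffusion in the critical window}
Set
$$\sigma_L=L^{1/(\alpha-1)},\qquad\theta_L=L\sigma_L^2,\qquad
c_L=\begin{cases}0&\alpha<2,\\c_gL\log L&\alpha=2,\\\rho_cL&\alpha>2.\end{cases}$$
If $S_n$ is a random walk with step law $\nu_\infty$, then $(S_{\lfloor uL\rfloor}-uc_L)/\sigma_L$ converges to a stable process $Z_u$ with L\'evy measure $c_gm^{-\alpha}dm$ on $(0,\infty)$. The density $q_u$ of $Z_u$ is smooth. It is positive exactly on $\bb I$, where $\bb I=(0,\infty)$ for $\alpha<2$ and $\bb I=\bb R$ otherwise. We say that $N=N_L$ is in the \emph{critical window} if
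\begin{equation}\label{window}
(N-c_L)/\sigma_L\longrightarrow s\in\bb I .
\end{equation}
For $2<\alpha<3$ this includes $N=\lfloor\rho_cL\rfloor$.

Let $\bb T=\bb R/\bb Z$, and let $\mc H$ be the space of mean-zero functions in $L^2(\bb T)$. For $u\in\bb T$ put $G_u(v)=\frac12-\{v-u\}$, where $\{\cdot\}$ is the fractional part. The \emph{height function}
$$h^L(\eta)=\sigma_L^{-1}\sum_{x}\eta_xG_{x/L}\in\mc H$$
is the mean-zero primitive of the density fluctuation field $\sigma_L^{-1}(\sum_x\eta_x\delta_{x/L}-N\,du)$. Let $Z^s$ be the bridge of $Z$ from $0$ to $s$ on $[0,1]$. Let $\pi$ be the law on $\mc H$ of the function $u\mapsto Z^s_u-su$ minus its mean.

A \emph{cylinder function} is a bounded smooth function, with bounded derivatives, of finitely many $(h,f_i)_{\mc H}$ with smooth $f_i\in\mc H$. For such $F$, with gradient $\nabla F\in\mc H$, put
$$\mc E(F)=\int\|\nabla F(h)\|_{\mc H}^2\,\pi(dh).$$

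Let $\mf m_L$ be probability measures on configurations. We write $\mf m_L\Rightarrow\mf m$ if the densities $d\mf m_L/d\mu_{L,N}$ are uniformly integrable and the law of $h^L$ under $\mf m_L$ converges weakly to $\mf m$. For example, $\mu_{L,N}\Rightarrow\pi$.

\begin{theorem}\label{limit}
Assume \eqref{window}.
\begin{enumerate}
\item The form $\mc E$ is well defined and closable in $L^2(\pi)$. Its closure, also denoted by $\mc E$, is a Dirichlet form with a positive spectral gap. Let $(P_t)$ be its semigroup.
\item If $\eta(0)$ has law $\mf m_L$ and $\mf m_L\Rightarrow\mf m$, then $h^L(\eta(\theta_Lt))$, $t\geq0$, converges to the Markov process with semigroup $(P_t)$ and initial law $\mf m$. The convergence holds for finite-dimensional distributions in $\mc H$, and in law in $D([0,\infty),H^{-1}(\bb T))$. The limit has continuous paths in $H^{-1}(\bb T)$.
\end{enumerate}
\end{theorem}

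Formally, the limit is the Langevin dynamics of $\pi$ driven by additive space-time white noise. At each fixed time it is a stable bridge, whose jumps are the clusters. It depends on $g$ only through $\alpha$, $c_g$ and, when $\alpha=2$, the drift of $Z$.

\subsection{$\Gamma$-convergence at the critical time scale}
The level-two rate function of the process is $I_L(\mf m_L)=\mc D(\sqrt{d\mf m_L/d\mu_{L,N}})$ \cite{DV}. For $\mf m\ll\pi$ set $\mc K(\mf m)=\mc E(\sqrt{d\mf m/d\pi})$, where $\mc E=\infty$ outside its domain.

\begin{theorem}\label{gamma}
Assume \eqref{window}.
\begin{enumerate}
\item If $\mf m_L\Rightarrow\mf m$, then $\liminf_L\theta_LI_L(\mf m_L)\ge\mc K(\mf m)$.
\item For each $\mf m\ll\pi$ there are $\mf m_L\Rightarrow\mf m$ with $\theta_LI_L(\mf m_L)\to\mc K(\mf m)$.
\item If $\theta'_L/\theta_L\to\infty$ and $\sup_L\theta_L'I_L(\mf m_L)<\infty$, then $\|\mf m_L-\mu_{L,N}\|_{TV}\to0$.
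\end{enumerate}
\end{theorem}

We do not prove (1) for sequences whose densities fail to be uniformly integrable.

\section{Main Estimates for Canonical Measures}\label{sec3}

The estimates of this section involve no geometry. Let $\Lambda$ be a set of $\ell\ge2$ sites, and let $\Omega_n$ be the set of configurations of $n$ particles on $\Lambda$. Write
$$\la H\ra_n=\sum_{\eta\in\Omega_n}\frac{H(\eta)}{a(\eta)},\qquad\mu_n(H)=\frac{\la H\ra_n}{\la1\ra_n}.$$
For $F:\Omega_n\to\bb R$ and $\zeta\in\Omega_{n-1}$, put
$$\osc F(\zeta)=\max_{x,y\in\Lambda}|F(\zeta+\e_x)-F(\zeta+\e_y)|.$$
Assume $n\ge\delta\ell$, and set
$$\xi=\xi(\ell,n),\qquad\lambda=1/\xi,\qquad\rho=\rho(\xi),\qquad M_0=\ell\xi^{1-\alpha},\qquad M=1+M_0 .$$
Then $\xi\ge c(g,\delta)>0$. The constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $g$ and $\delta$.

\begin{proposition}\label{poinc}
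For every $F:\Omega_n\to\bb R$,
$$\inf_{r\in\bb R}\la(F-r)^2\ra_n\lesssim\frac{M^2\xi^2}{M_0}\,\la(\osc F)^2\ra_{n-1}.$$
\end{proposition}

\begin{proposition}\label{add}
For every $F:\Omega_n\to\bb R$ and $z\in\Lambda$,
$$\big|\mu_n(F)-\mu_{n-1}(F(\cdot+\e_z))\big|^2\lesssim\mu_{n-1}\big((\osc F)^2\big).$$
\end{proposition}

Proposition \ref{add} would be immediate if $\mu_n$ dominated $\mu_{n-1}$ stochastically. It replaces this monotonicity, which is not available for condensing rates.

We write $\bar k=k+1$. The following bounds are used throughout:
\begin{equation}\label{elem}
\nu_\xi(k)\asymp\bar k^{-\alpha}e^{-\lambda k},\qquad\sum_kk^2\nu_\xi(k)\lesssim\xi^{3-\alpha},\qquad\rho\lesssim\xi,\qquad\rho(2\xi)-\rho(\xi)\lesssim\xi^{2-\alpha}.
\end{equation}
The last holds because $-d\rho/d\lambda$ is the variance of $\nu_\xi$.

\section{Poincar\'e Inequality under an Inequality Constraint}

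\begin{lemma}\label{bochner}
Let $\beta:\bb N\to(0,\infty)$ satisfy
\begin{equation}\label{beta}
\beta(k+1)\ge(1+c_1/\bar k)\beta(k)\quad(k\ge1),\qquad\beta(k)/\bar k^\alpha\le C_1\beta(j)/\bar j^\alpha\quad(k\le j).
\end{equation}
For $\zeta$ in a finite power of $\bb N$, put $|\zeta|=\sum_x\zeta_x$, $\beta(\zeta)=\prod_x\beta(\zeta_x)$ and $\nabla_xF(\zeta)=F(\zeta+\e_x)-F(\zeta)$. Then
$$\inf_r\sum_{|\zeta|\le n}\frac{(F(\zeta)-r)^2}{\beta(\zeta)}\le C\sum_x\sum_{|\zeta|<n}\frac{\bar\zeta_x^2\,(\nabla_xF(\zeta))^2}{\beta(\zeta)},$$
where $C$ depends only on $\alpha,c_1,C_1$.
\end{lemma}

\begin{proof}
Let $J_x(\zeta)=\bar\zeta_x^2\nabla_xF(\zeta)/\beta(\zeta)$ if $\zeta\geq0$ and $|\zeta|<n$, and let $J_x=0$ otherwise. On $\{|\zeta|\le n\}$ define
$$A^n_xF(\zeta)=\beta(\zeta)\big(J_x(\zeta)-J_x(\zeta-\e_x)\big)=\one\{|\zeta|<n\}\bar\zeta_x^2\nabla_xF(\zeta)-d(\zeta_x)\nabla_xF(\zeta-\e_x),$$
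where $d(k)=k^2\beta(k)/\beta(k-1)$ and $d(0)=0$. The generator $A=\sum_xA^n_x$ is irreducible and self-adjoint in $L^2(1/\beta)$. Its Dirichlet form is the double sum in the statement. By considering eigenfunctions, it suffices to bound this sum by $C\|AF\|^2$.

For $x\ne y$ and $|\zeta|<n$,
$$\nabla_xA_y^nF=A_y^{n-1}\nabla_xF-\one\{|\zeta|=n-1\}\,\bar\zeta_y^2\nabla_yF .$$
The operator $A_y^{n-1}$ is nonpositive in $L^2(\bar\zeta_x^2/\beta)$, since $\bar\zeta_x$ does not depend on $\zeta_y$. Summation by parts gives
$$(A^n_xF,A^n_yF)=-\sum_{|\zeta|<n}J_x\nabla_xA^n_yF\ge\sum_{|\zeta|=n-1}\beta J_xJ_y .$$
Since $\sum_{x\ne y}J_xJ_y\ge-\sum_xJ_x^2$, we obtain
$$\|AF\|^2\ge\sum_x\Big(\|A^n_xF\|^2-\sum_{|\zeta|=n-1}\beta J_x^2\Big).$$
Fix $x$ and the other coordinates, with sum $n-1-K$, $K\geq0$. It remains to prove that, with $J(-1)=0$,
\begin{equation}\label{hardy}
\sum_{k=0}^K\frac{\beta(k)}{\bar k^2}J(k)^2\le C\sum_{k=0}^K\beta(k)\big(J(k)-J(k-1)\big)^2+C\big(\beta(K+1)-\beta(K)\big)J(K)^2 .
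\end{equation}
For $K=0$ the right side is $C\beta(1)J(0)^2$, and the claim follows from \eqref{beta}. Let $K\ge1$. Since $\alpha>1$, \eqref{beta} gives
$$\sum_{k\le j}\frac{\beta(k)}{\bar k^2}\le\frac{C\beta(j)}{\bar j},\qquad\sum_{k\ge j}\frac1{\beta(k)}\le\frac{C\bar j}{\beta(j)}.$$
The product of these two sums is bounded. Muckenhoupt's criterion for the discrete Hardy inequality \cite{Miclo} therefore bounds $\sum_k\beta(k)\bar k^{-2}(J(k)-J(K))^2$ by the first term on the right of \eqref{hardy}. The remaining contribution is at most $C\beta(K)J(K)^2/\bar K$, which is bounded by the second term.
\end{proof}

\section{Proof of Proposition \ref{poinc}}

\subsection{The Stein kernel}
Let $\omega(k)=\omega_\xi(k)=\nu_\xi(k)^{-1}\sum_{j>k}(j-\rho)\nu_\xi(j)$. Its mean under $\nu_\xi$ is the variance of $\nu_\xi$, and
\begin{equation}\label{stein}
e^\lambda g(k)\omega(k-1)=\omega(k)+k-\rho,\qquad k\ge0 .
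\end{equation}
Here and below, a term with the factor $g(0)$ is zero. Put $\varphi(k)=(1\wedge\bar k/\xi)^\alpha$.

\begin{lemma}\label{omega}
We have $\omega(k)\asymp\omega(k+1)$, $\omega_{2\xi}\lesssim\omega$, and
$$\bar k(\bar k\wedge\xi)+\xi^2\varphi(k)\lesssim\omega(k)\lesssim\xi\bar k,\qquad|\omega(k+1)-\omega(k)|\lesssim\xi .$$
\end{lemma}

\begin{proof}
We have $\nu_\xi(k)\omega(k)=\sum_{i\le k<j}(j-i)\nu_\xi(i)\nu_\xi(j)$. Since $\nu_\xi(0)\asymp1$, it follows that
$$\omega(k)\asymp\bar k^\alpha\sum_{i\ge1}(k+i)^{1-\alpha}e^{-\lambda i}.$$
This gives every claim but the last. For the lower bounds, keep the terms $i\le\lceil\bar k\wedge\xi\rceil$ and $i\le\lceil\xi\rceil$, respectively.

By \eqref{stein} and \eqref{g},
$$\omega(k)-\omega(k-1)=(e^\lambda-1)\omega(k-1)-k+O(\xi).$$
This is $O(\xi)$ for $k\le\xi$. For $k>\xi$, use $a(k-1)/a(k-1+i)=1+O(i/k)$ to get
$$\omega(k-1)=\sum_{i\ge1}(k-1+i-\rho)e^{-\lambda i}\frac{a(k-1)}{a(k-1+i)}=\frac k{e^\lambda-1}+O(\xi^2),$$
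which gives the same conclusion.
\end{proof}

\subsection{Fields}
A \emph{field} is a family $V=(V_x)_{x\in\Lambda}$ of nonnegative functions on $\Omega_{n-1}$. Put $|V|=\sum_xV_x$ and $T_V(\eta)=\sum_xg(\eta_x)V_x(\eta-\e_x)$. Since $a(\zeta+\e_x)=g(\zeta_x+1)a(\zeta)$,
\begin{equation}\label{ibp}
\la HT_V\ra_n=\Big\la\sum_xV_x\,H(\cdot+\e_x)\Big\ra_{n-1}.
\end{equation}
For all $x,y$ we have $F(\zeta+\e_x)^2\le e^{\lambda/4}F(\zeta+\e_y)^2+C\xi(\osc F(\zeta))^2$. Hence, whenever $|V|=|V'|$,
\begin{equation}\label{lyap}
\la F^2(T_V-e^{\lambda/4}T_{V'})\ra_n\lesssim\xi\,\la|V|(\osc F)^2\ra_{n-1}.
\end{equation}

For $w:\bb N\to(0,\infty)$ let $V^w_x(\zeta)=w(\zeta_x)/\sum_zw(\zeta_z)$, and write $T_w$ for $T_{V^w}$. If $w(k)\asymp w(k+1)$, then $T_w\lesssim1$. Put $Q(\eta)=\sum_x\omega(\eta_x)$. By \eqref{stein} and Lemma \ref{omega},
\begin{equation}\label{Tomega}
e^\lambda T_\omega(\eta)=\sum_x\frac{\omega(\eta_x)+\eta_x-\rho}{Q(\eta-\e_x)}=1+\frac{n-\ell\rho+O(\xi)}{Q(\eta)} .
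\end{equation}
Indeed, the numerators are nonnegative and $O(\omega(\eta_x))$, while $Q(\eta-\e_x)$ is both comparable to $Q(\eta)$ and equal to $Q(\eta)+O(\xi)$. This calculation does not use \eqref{xi}. It therefore also holds at any other scale $\xi'\ge1$, with constants depending only on $g$.

\subsection{Reduction to configurations without too many large clusters}
Let
$$\chi_0(k)=a(k)e^{\lambda k/2}\sum_{j\le k}\frac{e^{-\lambda j/2}}{a(j)}\asymp\bar k^\alpha e^{\lambda k/2},\qquad\chi=\xi^{2-\alpha}\chi_0+\omega_{2\xi},\qquad X(\eta)=\frac1{M\xi^2}\sum_x\chi(\eta_x).$$
The function $\chi_0$ is increasing, and $e^{\lambda/2}g(k)\chi_0(k-1)=\chi_0(k)-1$. We need three properties of $X$.
\begin{itemize}
\item[(X1)] $\sum_x\bar\eta_x^\alpha\lesssim M\xi^\alpha X$ and $\sum_x\bar\eta_x^2\lesssim M\xi^2X$.
\item[(X2)] $X(\zeta+\e_x)\asymp X(\zeta)$ and $|X(\zeta+\e_x)-X(\zeta)|\lesssim\lambda(1+X(\zeta))$.
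\item[(X3)] For each $K'$ there is $K$ such that $X\ge K$ implies $Q\ge K'\xi^2$.
\end{itemize}
For the second bound in (X1), use $\omega_{2\xi}$ when $\bar k\le\xi$ and $\chi_0$ otherwise. For (X2), the recursion for $\chi_0$ and Lemma \ref{omega} give $|\chi(k+1)-\chi(k)|\lesssim\xi+\lambda\chi(k)$. For (X3), suppose that $Q\le K'\xi^2$. Then $\bar\eta_x\lesssim(1+K')\xi$ for every $x$. Hence $\chi(\eta_x)\le C(K')\omega(\eta_x)$ by Lemma \ref{omega}, and $X\le C(K')K'$.

By \eqref{stein} at scale $2\xi$ and \eqref{elem},
$$\sum_xe^{\lambda/2}g(\eta_x)\chi(\eta_x-1)=M\xi^2X-\ell\xi^{2-\alpha}+n-\ell\rho(2\xi)\ge M\xi^2X-CM\xi .$$
The denominators in $T_\chi$ are at most $M\xi^2X+C\xi$. Thus $T_\chi\ge e^{-\lambda/2}(1-C\lambda/X)$. On the other hand, $T_\omega\le e^{-\lambda}(1+C\xi/Q)$ by \eqref{Tomega}. By (X3), we can fix $K$ such that
$$T_\chi-e^{\lambda/4}T_\omega\ge c\lambda\quad\text{on }\{X\ge K\}.$$

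Let $f_1\in[0,1]$ be a Lipschitz function of $X$, equal to $0$ on $\{X\le K\}$ and to $1$ on $\{X\ge2K\}$. By (X2), there is $K_1\ge2K$ with $|f_1(\eta-\e_x)-f_1(\eta)|\lesssim\lambda\one\{X(\eta)\le K_1\}$. Therefore
$$T_{f_1V^\chi}-e^{\lambda/4}T_{f_1V^\omega}\ge c\lambda-C\lambda\one\{X\le K_1\},$$
and \eqref{lyap} yields
\begin{equation}\label{step1}
\la F^2\ra_n\lesssim\la F^2\one\{X\le K_1\}\ra_n+\xi^2\la(\osc F)^2\ra_{n-1}.
\end{equation}

\subsection{Turning a site into a reservoir}
We claim that there is a constant $K_2$ such that, for each $y\in\Lambda$,
\begin{equation}\label{step2}
\la F^2\one\{X\le K_1\}\ra_n\lesssim\lambda\la a(\eta_y)F^2\one\{X\le K_2\}\ra_n+\xi\la a(\zeta_y)\one\{X\le K_2\}(\osc F)^2\ra_{n-1}.
\end{equation}
Let $K_*\geq1$ be a large constant. The claim is trivial if $\xi\le K_*$. Otherwise put $\xi'=\xi/K_*\ge1$, and use primes for objects at scale $\xi'$. Let
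$$\psi(k)=a(k)\sum_{j\le k}\frac1{a(j)}\asymp a(k).$$
Then $g(k)\psi(k-1)=\psi(k)-1$, and $0\le\psi(k)-\psi(k-1)\lesssim\psi(k)/k$. Consider the fields
$$V_x=\psi(\zeta_y)V_x^{\omega'},\qquad\tilde V_x=\psi(\zeta_y)\one\{x=y\},$$
which have the same total mass. We have $T_{\tilde V}=\psi(\eta_y)-1$. Moreover,
$$T_V=\psi(\eta_y)T_{\omega'}-\big(\psi(\eta_y)-\psi(\eta_y-1)\big)g(\eta_y)V_y^{\omega'}(\eta-\e_y)\ge\psi(\eta_y)\Big(T_{\omega'}-\frac{C\xi'}{Q'}\Big).$$
Now $n-\ell\rho(\xi')\ge\xi=K_*\xi'$. By \eqref{Tomega} at scale $\xi'$, we can choose $K_*$, depending only on $g$, so that $T_V\ge e^{-K_*\lambda}\psi(\eta_y)$. Hence
$$T_V-e^{\lambda/4}T_{\tilde V}\ge1-C\lambda\psi(\eta_y).$$

Multiply both fields by a Lipschitz function $f_2\in[0,1]$ of $X$, equal to $1$ on $\{X\le K_1\}$ and to $0$ on $\{X\ge2K_1\}$. Since $T_V,T_{\tilde V}\lesssim\psi(\eta_y)$, (X2) gives $K_2\geq2K_1$ such that
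$$T_{f_2V}-e^{\lambda/4}T_{f_2\tilde V}\ge f_2-C\lambda\psi(\eta_y)\one\{X\le K_2\}.$$
Now \eqref{step2} follows from \eqref{lyap}.

\subsection{Conclusion}
Put $R=\xi M^{1/\alpha}$ and
$$\Psi(k)=(k/R)^\alpha+\frac{\bar k^2}{M\xi^2},\qquad\beta(k)=a(k)e^{\Psi(k)-\varepsilon k/R}.$$
For a small constant $\varepsilon>0$, this function satisfies \eqref{beta}. Indeed, $g(k+1)\ge1+c/\bar k$ for $k\ge1$. The increments of $\Psi(k)-\varepsilon k/R$ are at least $-\varepsilon/R$, and they are nonnegative for $k\ge R$.

Fix $y$, and identify $\eta\in\Omega_n$ with its restriction to $\Lambda\setminus\{y\}$. The restriction is an arbitrary configuration with at most $n$ particles. Its weight $1/\beta$ equals $e^{\varepsilon n/R}W_y(\eta)/a(\eta)$, where
$$W_y(\eta)=a(\eta_y)\exp\Big(-\frac{\varepsilon\eta_y}R-\sum_{x\ne y}\Psi(\eta_x)\Big).$$
Adding a particle at $x$ to the restriction corresponds to moving a particle from $y$ to $x$. Lemma \ref{bochner} therefore provides $r_y\in\bb R$ with
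\begin{equation}\label{step3}
\la W_y(F-r_y)^2\ra_n\lesssim\Big\la W_y\sum_{x\ne y}\bar\zeta_x^2\,(\osc F)^2\Big\ra_{n-1}.
\end{equation}

By (X1), $W_y\gtrsim a(\eta_y)$ on $\{X\le K_2\}$. To bound the weight on the right, put $t_x=(\zeta_x/R)^\alpha$. Then, pointwise,
$$\sum_yW_y\sum_{x\ne y}\bar\zeta_x^2\lesssim M\xi^2\sum_y(1+R^\alpha t_y)\exp\Big(-\varepsilon t_y^{1/\alpha}-\sum_{x\ne y}t_x\Big)\lesssim M\xi^2R^\alpha .$$
In the last step we used $\ell\lesssim R^\alpha$. We also used that $\sum_{x\ne y}t_x\ge\frac12\sum_xt_x$ for every $y$ except one site where $t_y$ is maximal, and that this site contributes $O(R^\alpha)$.

Apply \eqref{step2} to $F-r_y$ and sum over $y$. By \eqref{step3} and (X1),
$$\ell\inf_r\la(F-r)^2\one\{X\le K_1\}\ra_n\lesssim\big(\lambda M^2\xi^{\alpha+2}+M\xi^{\alpha+1}\big)\la(\osc F)^2\ra_{n-1}.$$
Since $M^2\xi^{\alpha+1}/\ell=M^2\xi^2/M_0\ge\xi^2$, combining this with \eqref{step1} proves Proposition \ref{poinc}. \qed

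\section{Proof of Proposition \ref{add}}

\subsection{Estimates for the stationary measure}
Fix a site $0\in\Lambda$. Under $\mathbf P$, let $(\eta_x)_{x\ne0}$ be independent with law $\nu_\xi$, and set
$$D=\sum_{x\ne0}(\eta_x-\rho),\qquad\eta_0=n-\sum_{x\ne0}\eta_x=\xi+\rho-D .$$
Then $\mathbf ED^2\lesssim M_0\xi^2$. Functions of the whole configuration $\eta$ are understood to vanish on $\{\eta_0<0\}$. Put $B=\sum_x\varphi(\eta_x)$, so that $Q\gtrsim\xi^2B$. Call $H\geq0$ \emph{invariant} if it is invariant under a transitive group of permutations of $\Lambda$.

\begin{lemma}\label{static}
There is a constant $K$ such that the following hold.
\begin{enumerate}
\item For each $p\ge1$, $\mathbf E[B^{-p};B\le2^{-\alpha}]\le C_pM_0M^{C_p}$.
\item The event $\mc A=\{\rho+\xi/2\le\eta_0\le K\xi M^{2/3},\ B\le KM^2\}$ satisfies $\mathbf P(\mc A)\gtrsim1/M$.
\item For invariant $H$, we have $e^{-CM^{2/3}}\mathbf E[H;\mc A]\lesssim\mu_n(H)\lesssim e^{CM^{2/3}}\mathbf E[H/B]$.
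\item $\mu_n(B^{-2})\lesssim M^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $B\le t^\alpha$ with $t\le1/2$. Then $\bar\eta_x\le t\xi$ for all $x$, and so $D\ge\xi/2$. Thus the sum $\sum_{x\ne0}\eta_x\one\{\bar\eta_x\le t\xi\}$ exceeds its mean by at least $\xi/2$. Rosenthal's inequality of order $2q$ gives
$$\mathbf P(B\le t^\alpha)\le C_q\big((M_0t^{3-\alpha})^q+M_0t^{2q+1-\alpha}\big)\le2C_qM_0M^{q-1}t^{q(3-\alpha)}.$$
Choose $q$ with $q(3-\alpha)>p\alpha$, and integrate.

(2) Cantelli's inequality gives $\mathbf P(D\le\xi/2)\ge c/M$. The sub-Gaussian lower tail of a sum of nonnegative variables gives
$$\mathbf P(D\le-t)\le\exp\Big(-\frac{t^2}{2\sum_{x\neq0}\mathbf E\eta_x^2}\Big)\le\exp\Big(-\frac{ct^2}{M\xi^2}\Big).$$
Also $\mathbf E\sum_{x\ne0}\varphi(\eta_x)\asymp M_0$, so Markov's inequality applies to $B$. For large $K$, each of the two upper bounds in $\mc A$ fails with probability at most $c/(4M)$.

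(3) By invariance, $\mu_n(H)=\ell\mu_n(\varphi(\eta_0)H/B)$. Hence
$$\mu_n(H)=\frac{\mathbf E[(\varphi\nu_\xi)(\eta_0)H/B]}{\mathbf E[(\varphi\nu_\xi)(\eta_0)/B]}.$$
Now use $\xi^{-\alpha}e^{-2\lambda k}\lesssim(\varphi\nu_\xi)(k)\lesssim\xi^{-\alpha}$, together with (1) and (2).

(4) For bounded $M$ this follows from (1) and (3). For large $M$, Chernoff's bound gives $\mathbf P(B\le cM)\le e^{-cM}$. By (1), (3) and the Cauchy--Schwarz inequality, this event contributes an exponentially small amount to $\mu_n(B^{-2})$.
\end{proof}

\subsection{Adding a particle}
Put $T=e^\lambda T_\omega$. By \eqref{Tomega} and $n-\ell\rho=\xi$, we have $T\asymp1$ and $|T-1|\lesssim\lambda/B$. By \eqref{ibp},
$$\kappa:=\frac{\la1\ra_{n-1}}{\la1\ra_n}=\mu_n(T_\omega)\asymp1,\qquad
\mu_{n-1}\Big(\sum_xV^\omega_xF(\cdot+\e_x)\Big)=\mu_n(F)+\frac{\Cov_{\mu_n}(F,T_\omega)}\kappa .$$
The left side of the second identity differs from $\mu_{n-1}(F(\cdot+\e_z))$ by at most $\mu_{n-1}(\osc F)$. In view of Proposition \ref{poinc}, it remains to show that
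\begin{equation}\label{varT}
\Var_{\mu_n}(T)\lesssim\lambda^2M_0/M^2 .
\end{equation}
For $M_0\ge1$, this follows from Lemma \ref{static}(4).

Let $M_0<1$, and put $r=e^\lambda(1+\alpha\lambda)$. By Lemma \ref{static}(3), it suffices to prove $\mathbf E[(T-r)^2/B]\lesssim\lambda^2M_0$. We always have $|T-r|\lesssim\lambda(1+1/B)$. By Chebyshev's inequality and Lemma \ref{static}(1), the event $\{|D|>\xi/2\}$ therefore contributes $O(\lambda^2M_0)$.

On $\{|D|\le\xi/2\}$ we have $\eta_0\ge\xi/2$, $B\gtrsim1$ and $Q\gtrsim\xi^2$. Put $Q_0=\sum_{x\ne0}\omega(\eta_x)$. The term $x=0$ of the sum in \eqref{Tomega} is
$$e^\lambda g(\eta_0)\Big(1-\frac{Q_0}{Q(\eta-\e_0)}\Big)=e^\lambda g(\eta_0)-\frac{Q_0}Q+O(Q_0/\xi^3).$$
The other terms add up to $(Q_0+D)/Q+O(Q_0/\xi^3)$. By \eqref{g},
$$g(\eta_0)=1+\alpha\lambda+O\big((|D|+\rho+1)/\xi^2\big).$$
Since also $|T-r|\lesssim\lambda$ on this event, we get
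$$(T-r)^2\lesssim\lambda^2\,\frac{Q_0+D^2+\rho^2+1}{\xi^2}.$$
Each of $\mathbf EQ_0$, $\mathbf ED^2$ and $\rho^2+1$ is $O(M_0\xi^2)$ by \eqref{elem}. This proves \eqref{varT} and the proposition. \qed

\section{Proof of Theorem \ref{gap}}

Take $\Lambda=\bb Z_L$ and $n=N$. The Dirichlet form can be written as
\begin{equation}\label{dir}
\mc D(F)=\kappa\sum_x\mu_{L,N-1}\Big(\big(F(\zeta+\e_{x+1})-F(\zeta+\e_x)\big)^2\Big).
\end{equation}
Thus $\kappa\,\mu_{L,N-1}((\osc F)^2)\le L\mc D(F)$. Proposition \ref{poinc} gives
$$t_{\rm rel}\lesssim M^2\xi^{\alpha+1}\asymp\xi^{\alpha+1}+L^2\xi^{3-\alpha}.$$
For the lower bound we distinguish two cases, according to a small constant $\varepsilon$ fixed in the first.

\emph{Case $M_0<\varepsilon$.} We may assume $\xi\ge8$. Let $\mc G$ be the event that, for some site $y$, every arc $I\not\ni y$ satisfies $|\sum_{x\in I}(\eta_x-\rho)|\le\xi/8$. On $\mc G$ the site $y$ is unique, and every arc containing it has $\sum_{x\in I}(\eta_x-\rho)\ge7\xi/8$. Kolmogorov's inequality and Lemma \ref{static}(1),(3) give $\mu_{L,N}(\mc G^c)\lesssim M_0$. Choose $\varepsilon$ so that this probability is at most $1/2$.

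Let $\Phi$ be Lipschitz, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac34,\infty)$. Put
$$F=\frac1L\sum_z\cos(2\pi z/L)\,\Phi\Big(\frac1\xi\sum_{x=z}^{z+\lfloor L/2\rfloor-1}(\eta_x-\rho)\Big).$$
On $\mc G$ we have $F=A_L\cos(2\pi y/L+\vartheta_L)$, with deterministic $\vartheta_L$ and $A_L\asymp1$. Since $y$ is uniform given $\mc G$, $\Var F\gtrsim1$. A jump changes $F$ by $O(1/(L\xi))$, and a jump from $\mc G$ does not change it. Hence $\mc D(F)\lesssim M_0/(L\xi^2)=\xi^{-\alpha-1}$, as required.

\emph{Case $M_0\ge\varepsilon$.} Take $F=\sum_x\cos(2\pi x/L)\eta_x$. Then $\mc D(F)\lesssim1/L$. By exchangeability,
$$\Var F\asymp\mu_{L,N}(H),\qquad H=\sum_x(\eta_x-N/L)^2,\qquad N/L=\rho+\xi/L .$$
We claim that $\mu_{L,N}(H)\gtrsim M\xi^2$. For bounded $M$, use Lemma \ref{static}(2),(3) and the bound $\eta_0-N/L\ge\xi/6$ on $\mc A$. For large $M$, note that $\nu_\xi([\rho+2\xi,\infty))\gtrsim\xi^{1-\alpha}$. By Chernoff's bound, at least $cM$ sites have $\eta_x\ge\rho+2\xi$, except on an event of $\mathbf P$-probability at most $e^{-cM}$. By Lemma \ref{static}(1),(3), that event is also negligible under $\mu_{L,N}$. This proves the claim, and so $t_{\rm rel}\gtrsim LM\xi^2\ge L^2\xi^{3-\alpha}$. \qed

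\section{Mosco Convergence in the Critical Window}

From now on assume \eqref{window}. Write $\sigma=\sigma_L$ and $\mc E_L=\theta_L\mc D$.

\subsection{Settings}
We use Gnedenko's local limit theorem \cite{GK}: for fixed $u>0$ and $\ell=uL+O(1)$,
$$\sup_n\big|\sigma\,\bb P(S_\ell=n)-q_u\big((n-uc_L)/\sigma\big)\big|\to0 .$$
It gives $\kappa\to1$. It also shows that the marginal of $\mu_{L,N}$ on an arc of $\lfloor3L/4\rfloor$ sites has a bounded density with respect to the product of the $\nu_\infty$, and that this density converges to the corresponding one for the stable bridge. There are two standard consequences.
\begin{itemize}
\item The law of $h^L$ converges to $\pi$ in the Skorokhod topology on $[0,1]$ (see \cite{Liggett}).
\item For each $\varepsilon>0$, all moments of $\#\{x:\eta_x\ge\varepsilon\sigma\}$ are bounded in $L$.
\end{itemize}
Both hold for $\mu_{L,N-1}$ as well.

Realize $\eta^L\sim\mu_{L,N}$, $\zeta^L\sim\mu_{L,N-1}$ and $h\sim\pi$ on one probability space, with expectation $\bb E$, so that both height functions converge to $h$ almost surely. Let $(u_i,m_i)$ be the positions and sizes of the jumps of $h$. The positions are dense, and no fixed point is a jump with positive probability. The point measures $\sum_x\delta_{(x/L,\eta^L_x/\sigma)}$ converge vaguely on $\bb T\times(0,\infty)$ to $\sum_i\delta_{(u_i,m_i)}$, and likewise for $\zeta^L$.

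For $F_L\in L^2(\mu_{L,N})$ and $F\in L^2(\pi)$, say that $F_L\to F$ \emph{strongly} if $F_L(\eta^L)\to F(h)$ in $L^2$. Say that $F_L\to F$ \emph{weakly} if the norms are bounded and $\mu_{L,N}(F_LH_L)\to\pi(FH)$ whenever $H_L\to H$ strongly. These are the notions of \cite{KS}.

\begin{proposition}\label{mosco}
The form $\mc E$ is well defined and closable, and its closure has the following properties.
\begin{enumerate}
\item Each $F$ in its domain is a strong limit of functions $F_L$ with $\mc E_L(F_L)\to\mc E(F)$.
\item If $F_L\to F$ weakly, then $\mc E(F)\le\liminf_L\mc E_L(F_L)$.
\end{enumerate}
\end{proposition}

\subsection{$\Gamma$-limsup part and closability}
Given $F_L$, define its discrete gradient $U_L(\zeta)\in\mc H$ by
$$U_L(\zeta)(v)=L\sigma\big(F_L(\zeta+\e_x)-F_L(\zeta+\e_{x+1})\big),\qquad v\in[x/L,(x+1)/L).$$
For $u<v$, the function $G_v-G_u$ equals $-\one_{[u,v)}$ up to a constant. Together with \eqref{dir}, this gives
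\begin{equation}\label{U}
\mc E_L(F_L)=\kappa\,\bb E\|U_L(\zeta^L)\|^2,\qquad(U_L(\zeta),G_{y/L}-G_{x/L})=\sigma\big(F_L(\zeta+\e_y)-F_L(\zeta+\e_x)\big).
\end{equation}
If $F_L=F\circ h^L$ for a cylinder function $F$, Taylor's formula shows that $U_L(\zeta^L)\to\nabla F(h)$ boundedly in $\mc H$. Thus $\mc E_L(F_L)\to\mc E(F)$. Once closability is known, a diagonal argument gives (1).

We integrate by parts along transfers of mass between two clusters. For a cylinder function $\Phi$ and $f_1,f_2\in C_c^\infty(\bb T\times(0,\infty))$, put
$$\Theta_{ij}=\Phi(h)f_1(u_i,m_i)f_2(u_j,m_j),\qquad Y=\sum_{i\ne j}\Theta_{ij}(G_{u_j}-G_{u_i}),$$
$$Y^*=\sum_{i\ne j}\Big[\Big(\frac\alpha{m_j}-\partial_j\Big)-\Big(\frac\alpha{m_i}-\partial_i\Big)\Big]\Theta_{ij}.$$
Here $\partial_j$ is the derivative along $(h,m_j)\mapsto(h+tG_{u_j},m_j+t)$. We call linear combinations of such $Y$ \emph{test fields}, and take the same combinations of the $Y^*$.

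\begin{lemma}\label{test}
Test fields are dense in $L^2(\pi;\mc H)$. If $F_L\to F$ weakly and $\mc E_L(F_L)\to E_*<\infty$, then
\begin{equation}\label{dual}
|\pi(FY^*)|\le E_*^{1/2}\,\|Y\|_{L^2(\pi;\mc H)}
\end{equation}
for each test field $Y$. For cylinder $F$, we have $\pi(FY^*)=\pi((\nabla F,Y))$.
\end{lemma}

\begin{proof}
Define $\Theta_{xy}$ and $Y_L$ on configurations by the same formulas, with $h^L$ and the points $(x/L,\zeta_x/\sigma)$. By \eqref{U} and the change of variables used in \eqref{ibp},
\begin{equation}\label{dibp}
\kappa\,\bb E(U_L(\zeta^L),Y_L(\zeta^L))=\mu_{L,N}(F_LY_L^*),
\end{equation}
where
$$Y_L^*(\eta)=\sigma\sum_{x\ne y}\big[g(\eta_y)\Theta_{xy}(\eta-\e_y)-g(\eta_x)\Theta_{xy}(\eta-\e_x)\big].$$
Only sites with at least $\varepsilon\sigma$ particles contribute, for some $\varepsilon>0$. At such sites, $\sigma(g(\eta_y)-1)=\alpha\sigma/\eta_y+o(1)$. Taylor's formula gives $Y_L(\zeta^L)\to Y$ and $Y^*_L(\eta^L)\to Y^*$ almost surely. Both are bounded by a constant times the square of the number of contributing sites, so they also converge in $L^2$. The two formulas now follow by passing to the limit in \eqref{dibp}.

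Suppose that $U\in L^2(\pi;\mc H)$ is orthogonal to all test fields. Varying $\Phi$ shows that, for each pair $f_1,f_2$, almost surely
$$\sum_{i\ne j}f_1(u_i,m_i)f_2(u_j,m_j)(U,G_{u_j}-G_{u_i})=0 .$$
A countable family of such pairs isolates any two jumps. Thus $u\mapsto(U,G_u)$ is constant on the jump positions. It is continuous, hence constant on $\bb T$. Its derivative is $-U$, so $U=0$.
\end{proof}

The lemma shows that $\nabla F$ is determined by the class of $F$ in $L^2(\pi)$, and that $\nabla$ has a densely defined adjoint. Hence $\mc E$ is closable. The identity $\pi(FY^*)=\pi((\nabla F,Y))$ extends to the domain of the closure.

\subsection{$\Gamma$-liminf part}
Passing to a subsequence, assume that $F_L\to F$ weakly and $\mc E_L(F_L)\to E_*<\infty$. If $F$ belongs to the domain of $\mc E$, then \eqref{dual} and the density of test fields give $\mc E(F)\le E_*$. It therefore suffices to prove that $F$ belongs to the domain. This is where Proposition \ref{add} is needed.

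\emph{Step 1: conditioning on block masses.} Fix $k\ge3$ and $\tau\in[0,1/k)$. Divide $\bb T$ into the arcs $I_j=\tau+[j/k,(j+1)/k)$, $j\in\bb Z_k$. Let $n_j$ be the number of particles at the sites $x$ with $x/L\in I_j$, and put $\mathbf n=(n_j)$. Almost surely,
$$t_j^L:=\frac{n_j-c_L/k}\sigma\longrightarrow t_j^\tau(h):=h\Big(\tau+\frac{j+1}k\Big)-h\Big(\tau+\frac jk\Big)+\frac sk .$$
The vector $t^\tau(h)$ has the density $w(t)\propto\prod_jq_{1/k}(t_j)$ on $O=\{t\in\bb I^k:\sum_jt_j=s\}$. This density does not depend on $\tau$. By the local limit theorem, the rescaled point probabilities of $t^L$ converge to $w$ locally uniformly on $O$, for both $N$ and $N-1$ particles. Put
$$\phi_L(\mathbf n)=\mu_{L,N}(F_L\mid\mathbf n),\qquad\phi(\tau,t)=\pi(F\mid t^\tau=t),$$
choosing a jointly measurable version of $\phi$. Weak convergence of $F_L$ implies that $\phi_L$, viewed as a step function of $t^L$, converges weakly to $\phi(\tau,\cdot)$ in $L^2_{\rm loc}(O)$.

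Fix a compact set $O'\subset O$. For large $L$ and $t^L\in O'$, every block has density at least $\delta=1\wedge(\rho_c/2)$. Given $\mathbf n$, the blocks are independent and have canonical laws. Let $\mathbf n$ have total $N-1$. Apply Proposition \ref{add} in block $j$ and in block $j-1$, and average over the other blocks. Each oscillation is bounded by a sum over $O(L/k)$ bonds, so
$$\big(\phi_L(\mathbf n+\e_j)-\phi_L(\mathbf n+\e_{j-1})\big)^2\lesssim\frac Lk\sum_x\mu_{L,N-1}\Big(\big(F_L(\zeta+\e_{x+1})-F_L(\zeta+\e_x)\big)^2\,\Big|\,\mathbf n\Big).$$
The sum runs over the bonds inside $I_{j-1}\cup I_j$. The implicit constant depends only on $g$; in particular, it does not depend on $k$, $\tau$ or $O'$.

Multiply by $k\sigma^2$, sum over $j$, and average over $\mathbf n$ with $t^L\in O'$. By \eqref{dir}, the right side becomes $O(\mc E_L(F_L))$. Let $L\to\infty$, and then let $O'$ increase to $O$. We find that $\phi(\tau,\cdot)$ has weak derivatives $D_j\phi$ in the directions $\e_j-\e_{j-1}$, and that
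\begin{equation}\label{block}
k\sum_j\int_O(D_j\phi(\tau,t))^2w(t)\,dt\lesssim E_* .
\end{equation}

\emph{Step 2: averaging over the position of the blocks.} Let $\phi$ be any function such that $\phi$ and all $D_j\phi$ belong to $L^2(d\tau\,w\,dt)$. We claim that
$$F^\phi(h)=k\int_0^{1/k}\phi(\tau,t^\tau(h))\,d\tau$$
belongs to the domain of $\mc E$, and that
\begin{equation}\label{avg}
\mc E(F^\phi)\le k^2\int_0^{1/k}\sum_j\int_O(D_j\phi)^2w\,dt\,d\tau .
\end{equation}

The map $\phi\mapsto F^\phi$ is bounded in $L^2$, and the closed form $\mc E$ is lower semicontinuous. By truncation, cutoff and mollification, we may therefore assume $\phi\in C_c^\infty((0,1/k)\times O)$. The cutoffs in $t$ can be chosen with vanishing energy. For $\alpha\ge2$ this holds because $O$ is a hyperplane. For $\alpha<2$ it holds because $q_{1/k}$ vanishes to infinite order at $0$.

Let $h^\varepsilon$ be the convolution of $h$ with a smooth approximate identity. The function $h\mapsto F^\phi(h^\varepsilon)$ is a limit of cylinder functions in the form norm, by Riemann sums in $\tau$. Its gradient is a mollification of the function
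$$\tau+j/k\longmapsto-k\,D_j\phi(\tau,t^\tau(h^\varepsilon)).$$
Mollification contracts the $L^2$ norm. Also, $t^\tau(h^\varepsilon)\to t^\tau(h)$ for almost every $\tau$. Dominated convergence and lower semicontinuity now give \eqref{avg}.

\emph{Step 3: refining the blocks.} By \eqref{block} and \eqref{avg}, the functions
$$F_k=k\int_0^{1/k}\pi(F\mid t^\tau)\,d\tau$$
satisfy $\mc E(F_k)\lesssim E_*$, uniformly in $k$. We check that $F_k\to F$ in $L^2(\pi)$. The maps $F\mapsto F_k$ are contractions, so it is enough to consider bounded Lipschitz $F$. For these the claim holds because the mean-zero step approximation of $h$ on the arcs $I_j$ is a function of $t^\tau$, and converges to $h$ in $\mc H$ uniformly in $\tau$.

By lower semicontinuity, $F$ belongs to the domain of $\mc E$. This completes the proof of Proposition \ref{mosco}. \qed

\section{Proofs of Theorems \ref{limit} and \ref{gamma}}

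As $\xi\to\infty$, we have $\rho(\xi)\asymp\xi^{2-\alpha}$ for $\alpha<2$, $\rho(\xi)=c_g\log\xi+O(1)$ for $\alpha=2$, and $\rho_c-\rho(\xi)\asymp\xi^{2-\alpha}$ for $\alpha>2$. Thus \eqref{xi} and \eqref{window} imply $\xi\asymp\sigma_L$. Theorem \ref{gap} then gives
\begin{equation}\label{crit}
t_{\rm rel}\asymp\theta_L,
\end{equation}
with constants that may now depend on $s$.

Let $P^L_t=e^{t\theta_L\mc L}$. Mosco convergence implies strong convergence of semigroups \cite[Theorem 2.4]{KS}. So Proposition \ref{mosco} gives $P^L_tF_L\to P_tF$ strongly whenever $F_L\to F$ strongly.

Suppose that $\mf m_L\Rightarrow\mf m$, with densities $f_L$. The variables $f_L(\eta^L)$ are weakly relatively compact in $L^1$. The conditional expectation given $h$ of any limit point is a density $f$ of $\mf m$ with respect to $\pi$. Consequently,
\begin{equation}\label{ui}
\mu_{L,N}(f_LH_L)\to\pi(fH)\quad\text{if the $H_L$ are uniformly bounded and $H_L\to H$ strongly.}
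\end{equation}

\begin{proof}[Proof of Theorem \ref{limit}]
Closability was proved above. The semigroup $(P_t)$ is Markov, being a limit of Markov semigroups. The spectral gap follows from \eqref{crit} and Proposition \ref{mosco}(1). Convergence of finite-dimensional distributions follows from the Markov property, the convergence of the semigroups and \eqref{ui}.

By uniform integrability, it is enough to prove tightness for the stationary process. Let $(b_j)_{j\geq1}$ be the trigonometric basis of $\mc H$. A particle jump changes $(h^L,b_j)$ by at most $\sqrt2/(L\sigma_L)$, and the total jump rate after acceleration is $O(L\theta_L)=O((L\sigma_L)^2)$. The Dynkin martingale of this coordinate therefore has vanishing jumps, and its predictable quadratic variation grows at a rate bounded uniformly in $L$ and $j$.

By reversibility, the increments of the coordinate on $[0,t_0]$ are half the sum of increments of such a martingale and of its analogue for the time-reversed process \cite{LZ}. Hence each coordinate is tight with continuous limits. By Doob's inequality,
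$$\bb E\sup_{t\le t_0}\big(h^L(\eta(\theta_Lt))-h^L(\eta(0)),b_j\big)^2\le Ct_0 .$$
Since $\sum_jj^{-2}<\infty$ and the initial laws are tight, the processes are tight in $D([0,t_0],H^{-1}(\bb T))$, with continuous limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gamma}]
(1) We use the semigroup form of the variational formula, as in \cite{DV,Choi}. For $t>0$ and $H_L>0$, the spectral theorem and the arithmetic--geometric mean inequality give
$$t\,\theta_LI_L(\mf m_L)\ge1-\mu_{L,N}\big(\sqrt{f_L}\,P_t^L\sqrt{f_L}\big)\ge1-\mu_{L,N}\big(f_L\,P_t^LH_L/H_L\big).$$
Take $H=\varepsilon\vee(\sqrt f\wedge r)$, and let $H_L\to H$ strongly with values in $[\varepsilon,r]$. By \eqref{ui}, the last expectation converges to
$$\pi(fP_tH/H)\le\pi\big(\sqrt fP_t\sqrt f\big)+\varepsilon+\pi\big(f;\sqrt f>r\big).$$
Let $\varepsilon\to0$ and $r\to\infty$, divide by $t$, and let $t\to0$.

(2) Choose $F_L\to\sqrt f$ strongly. If $\mc K(\mf m)<\infty$, choose them as in Proposition \ref{mosco}(1). The measures $\mf m_L\propto F_L^2\mu_{L,N}$ satisfy $\mf m_L\Rightarrow\mf m$. The conclusion follows from $\mc E_L(|F_L|)\le\mc E_L(F_L)$ and part (1).

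(3) By \eqref{crit}, $\Var(\sqrt{f_L})\le t_{\rm rel}I_L(\mf m_L)\to0$. Hence $\mu_{L,N}(|f_L-1|)\to0$.
\end{proof}

\end{document}
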